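# The Erdős–Sós forbidden intersection problem in the linear range: sets, codes and permutations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the largest families in which no two members meet in exactly $t-1$ points, for all $t\le ck$, in three settings: $k$-subsets of $[n]$ with $n\ge(2+\zeta)k$, words of length $k$ over any alphabet of size at least $3$, and permutations of $k$ points. The constant $c>0$ depends only on $\zeta$ for sets and is absolute for words and permutations. The main step shows that every such family becomes $t$-intersecting after deleting a part that is exponentially small compared with the extremal size.

## 1. Introduction

A family is *$s$-avoiding* if no two members meet in exactly $s$ points, and *$t$-intersecting* if any two members meet in at least $t$ points. Erdős and Sós asked in 1971 for the largest $(t-1)$-avoiding family of $k$-subsets of $[n]$. Every $t$-intersecting family is $(t-1)$-avoiding, and the central question is when nothing larger exists. The same question arises for words and permutations. We identify these with their graphs $\{(i,x_i):i\in[k]\}$, so that intersection size counts agreements.

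Fix $0<\zeta\le1$. Throughout, $\Omega\subseteq\binom Vk$ is one of the following spaces.

* **(S)** $\Omega=\binom{[n]}k$ and $V=[n]$, where $n\ge(2+\zeta)k$.
* **(C)** $\Omega=[m]^k$ and $V=[k]\times[m]$, where $m\ge3$.
* **(P)** $\Omega=S_k$ and $V=[k]\times[k]$.

In (C) and (P) we take $\zeta=1$. In all cases put $m=|V|/k$. A *face* is a subset of a member of $\Omega$. A face of size $\ell$ lies in $N_\ell$ members, where $N_\ell$ is $\binom{n-\ell}{k-\ell}$, $m^{k-\ell}$ or $(k-\ell)!$ respectively. A *ball* is a family
$$\mathcal B(J)=\{x\in\Omega:|x\cap J|\ge t+r\},\qquad J\text{ a face},\quad |J|=t+2r,\quad 0\le r\le \frac{t-1}{m-2}.$$
Balls are $t$-intersecting.

**Theorem 1.** *There is $C=C(\zeta)$ such that, whenever $t\ge1$ and $k\ge Ct$, every largest $(t-1)$-avoiding subfamily of $\Omega$ is a ball.*

Thus for sets and codes the answer is the Ahlswede–Khachatrian bound for $t$-intersecting families [1, 2], and for permutations it is $(k-t)!$. No upper bound on $n$ or $m$ is needed.

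The range is optimal up to the value of $C$. For example, if $t\le k\le2t-2$ and $m$ is a large prime, a Reed–Solomon code of dimension $t-1$ is $(t-1)$-avoiding and larger than every ball.

The main ingredient applies to all avoiding families, whatever their size.

**Theorem 2.** *There are $C,c>0$, depending only on $\zeta$, such that if $k\ge Ct$, then every $(t-1)$-avoiding $A\subseteq\Omega$ has a $t$-intersecting subfamily $A'$ with $|A\setminus A'|\le e^{-ck}N_t$.*

### Previous results

**Sets.** Frankl and Füredi [8] solved the problem for $k\ge2t$ and $n\ge n_0(k)$. Together with the work of Keller and Lifshitz [15] and of Ellis, Keller and Lifshitz [6], this covers $2t\le k\le(\frac12-\zeta)n$ with $n\ge n_0(t,\zeta)$. Kupavskii and Zakharov [18] treated $t=k^\beta$ and $n=k^\alpha$ with $\beta<\frac12$, $\alpha>1+2\beta$ and $k$ large. The range $k\ge\mathrm{poly}(t)$, $n\ge\mathrm{poly}(t)k$ is announced in [11].

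When $t,k,n$ are all proportional, the classical bounds are not exact. Frankl and Wilson [10] give $\binom n{k-t}$ when $k\ge 2t-1$ and $k-t+1$ is a prime power. Frankl and Rödl [9] give an exponential saving with a non-sharp exponent.

**Codes.** Keevash, Lifshitz, Long and Minzer [13] proved case (C) for $k\ge k_0(t)$, with $k_0$ superexponential. Iarovikova, Noskov, Sokolov and Terekhov [11] reached $k\ge Ct^3\log t$, for alphabets of size at least $Ct^{300}$.

**Permutations.** The best range was $t\le ck/\log k$, due to Keller, Lifshitz and Sheinfeld [17]. They prove a two-family statement, and show that it is false beyond that order.

Our results do not cover $n=(2+o(1))k$ or the binary alphabet. For the latter see Jiang and Yang [12].

### Method

As in [6, 13], we combine approximation, stability and a local argument. The new approximation, Theorem 2, has two parts. Section 3 shows that an $(s+1)$-avoiding family becomes $s$-avoiding after deleting a subfamily that is sparse above every small face. Section 4 shows by entropy that an avoiding family which is sparse above every small face is small. Sections 5 and 6 give the local and stability arguments, with losses that are subexponential in $k$.

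## 2. Conventions and quoted results

Constants depend only on $\zeta$, and $k/t$ is assumed sufficiently large, except in Lemmas 5, 6 and 9. Logarithms are natural, and $\mathrm H$ denotes entropy. We call the coordinates of a word or permutation its *rows*, and the values of a permutation its *columns*. For a face $L$ put
$$A[L]=\{x\in A:L\subseteq x\},\qquad \mu_L(A)=|A[L]|/N_{|L|}.$$

Put $\tau=t\log(k/t)$. Then $\tau\ge\max(t,\log k)$, and $\tau/k\to0$ as $k/t\to\infty$. Also $\sum_{i\le t}\binom ki=e^{O(\tau)}$. For $\ell\le k/2$,
$$m/2\le N_\ell/N_{\ell+1}\le 2m,\qquad N_\ell\ge(m/6)^{k-\ell}.\tag{1}$$
For a ball we have $r=O(t/m)$, so $|J|=O(t)$ and $m^r=e^{O(t)}$. In case (S),
$$\binom{n-\ell}{k-a}\ge N_a\,e^{-O(t)}\qquad\text{for }0\le a\le\ell=O(t).\tag{2}$$

We use the following known results.

**(Q1)** (Keevash and Long [14].) For $0<\varepsilon<\frac12$ there is $\delta>0$ with the following property. If $q\ge3$, $\varepsilon n<d<(1-\varepsilon)n$, and a code in $[q]^n$ has no two words at Hamming distance $d$, then it has at most $q^{(1-\delta)n}$ words.

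**(Q2)** (Keller, Lifshitz, Minzer and Sheinfeld [16].) If $k/t$ exceeds an absolute constant, every $t$-intersecting $A\subseteq S_k$ with $|A|\ge\frac34(k-t)!$ lies in $\Omega[J]$ for a face $J$ of size $t$.

**(Q3)** (The weighted complete intersection theorem [2, 7].) Let $t\ge2$, $m\ge3$ and $k\ge3t$. Give $u\subseteq[k]$ weight $(m-1)^{k-|u|}$. Every $t$-intersecting family of maximum weight has the form $\{u:|u\cap I|\ge t+r\}$, with $|I|=t+2r$ and $r\le(t-1)/(m-2)$.

**(Q4)** (Bollobás and Thomason [5].) If a family contains a fraction $\beta$ of the $a$-subsets of a set, and $1\le b\le a$, then at least a fraction $\beta^{b/a}$ of the $b$-subsets lie inside a member.

**(Q5)** (Han's inequality.) The average of $\mathrm H(Z_i:i\in I)$ over the $j$-subsets $I$ of $[h]$ is at least $\frac jh\mathrm H(Z_1,\dots,Z_h)$.

## 3. From avoiding $s+1$ to avoiding $s$

**Lemma 3.** *There is $c>0$ such that the following holds. Let $0\le s\le t-2$ and let $A\subseteq\Omega$ be $(s+1)$-avoiding. Then there is $D\subseteq A$ such that $A\setminus D$ is $s$-avoiding and $\mu_L(D)\le e^{-ck}$ for every face $L$ with $|L|\le3t$.*

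The counting below is in the spirit of the encoding argument of [3]. The polynomial argument in case (C) adapts that of [4].

**Proof.** Let $x,y\in A$ meet in a set $K$ of size $s$. We choose random $\rho$-sets $R,R'\subseteq V\setminus(x\cup y)$ with exactly one common element $v$.

* In (S) and (P), choose uniformly among all such pairs. In (S) take $\rho=\lceil\eta k\rceil$ for a small constant $\eta$. In (P) take $\rho=bk$ for a large integer constant $b$.
* In (C), take $\rho=\lfloor k/3\rfloor$. Choose uniformly two $\rho$-sets $I,I'$ of rows not used by $K$, with $|I\cap I'|=1$. For $i\in I\cup I'$ choose independent uniform symbols $z_i\notin\{x_i,y_i\}$. Put $R=\{(i,z_i):i\in I\}$ and $R'=\{(i,z_i):i\in I'\}$.

The distribution is symmetric in $R$ and $R'$, and given $R$, the element $v$ is uniform in $R$.

Call $w\in R$ *live* if some member of $A$ contains $K\cup\{w\}$ and is contained in $x\cup R$. Define live elements of $R'$ in the same way, using $y$. Since
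$$(x\cup R)\cap(y\cup R')=K\cup\{v\}$$
and $A$ is $(s+1)$-avoiding, $v$ cannot be live on both sides. So on at least one side the expected number of live elements is at most $\rho/2$.

Let $D$ consist of those $x\in A$ for which this happens on the side of $x$, for some partner $y$. Then $A\setminus D$ is $s$-avoiding. Fix a partner for each $x\in D$. Call $R$ *good* for $x$ if it has at most $0.55\rho$ live elements. By Markov's inequality, $R$ is good with probability at least $1/11$.

Fix $L$, and fix an $s$-set $K$ such that $F=K\cup L$ is a face. Put $h=k-|F|\ge0.99k$. Let $B$ consist of the members of $D[L]$ that meet their partner in $K$. It suffices to show that $\mu_F(B)\le e^{-c'k}$ for a constant $c'>0$, because
$$\sum_KN_{|K\cup L|}=\binom ksN_{|L|}\le e^{O(\tau)}N_{|L|}.$$
We use the following consequence of the definitions: if $R$ is good for $x\in B$, then the members of $B$ inside $x\cup R$ together cover at most $0.55\rho$ elements of $R$.

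**Cases (S) and (P).** Count pairs $(x,W)$ with $x\in B$ and $W=x\cup R$ for a good $R$. For each $W$ that occurs, the members of $B$ inside $W$ have a union of size at most $k+0.55\rho$. Let $\Pi$ be the largest number of members of $\Omega[F]$ inside a set of at most that size. Then
$$\frac{|B|}{11}\binom{|V|-2k}{\rho}\le\binom{|V|-|F|}{h+\rho}\,\Pi.\tag{3}$$

In (S) we have
$$\Pi\le\binom{h+\rho}h\Big(\frac\rho h\Big)^{0.45\rho},\qquad \binom{n-|F|}{h+\rho}\binom{h+\rho}h=N_{|F|}\binom{n-k}\rho .$$
If $\rho\le\zeta k/2$, then $\binom{n-k}\rho\le(1+2/\zeta)^\rho\binom{n-2k}\rho$. Hence, for small enough $\eta$,
$$\mu_F(B)\le11(1+2/\zeta)^\rho(\rho/h)^{0.45\rho}\le11\cdot2^{-\rho}.$$

In (P), $\Pi$ is the permanent of an $h\times h$ zero-one matrix with at most $h+0.55bk$ ones. Bregman's theorem bounds it by $\prod_i(d_i!)^{1/d_i}$, where the $d_i$ are the row sums. Since $(d!)^{1/d}\le1.01d/e+O(1)$, the AM–GM inequality gives $\Pi\le(0.6b/e)^h$ for large $b$. Also
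$$\binom{k^2}{h+\rho}\le\binom{k^2}\rho\Big(\frac kb\Big)^h\le e^{4b}\binom{k^2-2k}\rho\Big(\frac kb\Big)^h.$$
So (3) gives $|B|\le11e^{4b}(0.6k/e)^h\le11e^{4b}(0.61)^h\,h!$, as required.

**Case (C).** Choose $x$ uniformly from $\Omega[F]$, and independently a uniform $\rho$-set $I$ of rows not used by $K$. For each $i\in I$ choose a uniform triple of symbols $Q_i$ containing $x_i$.

If $x\in B$ has partner $y$, then choosing $z_i$ uniformly from $Q_i\setminus\{x_i,y_i\}$ gives $R$ its correct distribution, by symmetry. Let $\mathcal E$ be the event that $x\in B$ and some such choice of the $z_i$ is good. Then $\Pr(\mathcal E)\ge\mu_F(B)/11$.

Let $I_0$ be the set of rows in $I$ not used by $L$, and put $\rho_0=|I_0|\ge\rho-3t$. Condition on $I$, on the triples, and on $x$ outside $I_0$. Then $x$ is uniform in $\prod_{i\in I_0}Q_i$, which we identify with $\{0,1,2\}^{\rho_0}$. Let $B'$ be the set of points at which $\mathcal E$ holds. Each $x\in B'$ lies in a box $\prod_{i\in I_0}\{x_i,z_i\}$ containing at most $2^{0.55\rho}\le2^{0.56\rho_0}$ points of $B'$.

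Choose $x^1,x^2,\ldots\in B'$ greedily, each outside the boxes of the earlier points, until the boxes cover $B'$. Let $w^a_i$ be the symbol omitted by the $a$-th box in row $i$, and put
$$f_a(u)=\prod_{i\in I_0}(u_i-w_i^a).$$
Then $f_a(x^a)\ne0$, while $f_a(x^{a'})=0$ for $a'>a$. So the $f_a$ are linearly independent multilinear polynomials, and there are at most $2^{\rho_0}$ boxes. Therefore
$$|B'|/3^{\rho_0}\le(2^{1.56}/3)^{\rho_0}\le0.99^{\rho-3t}.$$
This bounds $\Pr(\mathcal E)$ and completes the proof. ∎

## 4. Large avoiding families are dense above a small face

Lemma 3 already gives Theorem 2 when $t\log m$ is small compared with $k$. The next result removes that restriction.

**Proposition 4.** *Let $A\subseteq\Omega$ be $(t-1)$-avoiding with $|A|\ge\delta N_t$, where $0<\delta\le1$. Then some face $L$ with $|L|\le3t$ satisfies*
$$\mu_L(A)\ge\delta^{1+O(t/k)}e^{-O(\tau)}.$$

We first work with arbitrary uniform families, and with absolute constants. Suppose that
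$$k\ge10t,\qquad |V|=mk,\qquad m\ge(k/t)^2.\tag{4}$$
Let $X$ be a uniform member of a nonempty $(t-1)$-avoiding family $A\subseteq\binom Vk$. A *kernel* is a random set $\mathbf L\subseteq X$ with $|\mathbf L|\le3t$, having any joint distribution with $X$. Its *defect* is
$$\Delta(\mathbf L)=\mathbb E\,b_{|\mathbf L|}-\mathrm H(X\mid\mathbf L)\ge0,\qquad\text{where } b_\ell=\log\binom{|V|-\ell}{k-\ell}.$$

Put $q=\lfloor m^{1/4}\rfloor\ge3$. For $1\le g\le t$, let $e^{-\phi(g)}$ be the largest density of a $(g-1)$-avoiding code in $[q]^{2t}$. Put $\phi(0)=0$.

**Lemma 5.** *Assume (4). For every kernel $\mathbf L$ there are a random variable $g\in\{0,\dots,t\}$ and a kernel $\mathbf L'$ such that*
$$\mathbb E\,\phi(g)\le\frac{6t}k\Delta(\mathbf L)+O(t),\tag{5}$$
$$\Delta(\mathbf L')\le\Delta(\varnothing)-(t-\mathbb Eg)\log m+O(\tau).\tag{6}$$

**Proof.** Put $h=k-|\mathbf L|\ge0.7k$. List $X\setminus\mathbf L$ in a uniformly random order as $X_1,\dots,X_h$. Choose uniformly disjoint $(q-1)$-sets $R_1,\dots,R_h\subseteq V\setminus X$, and put $W_i=R_i\cup\{X_i\}$. Define
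$$U=(X_1,\dots,X_{2t}),\qquad W=(W_1,\dots,W_{2t}),\qquad P=\mathbf L\cup\bigcup_{i>2t}W_i.$$
We also regard $U$ as a set. Note that $X\setminus U\subseteq P$, and that $P$ is disjoint from $W_1,\dots,W_{2t}$.

*Step 1: $U$ has high entropy.* Condition on $\mathbf L=L$. If $X\setminus L$ were uniform in $\binom{V\setminus L}h$, then given all the $W_i$, the tuple $(X_i)$ would be uniform in $\prod_iW_i$. The chain rule for relative entropy with respect to that distribution gives
$$h\log q-\mathrm H(X_1,\dots,X_h\mid W_1,\dots,W_h,\mathbf L=L)\le b_{|L|}-\mathrm H(X\mid\mathbf L=L).$$
The pairs $(X_i,W_i)$ are exchangeable. Apply (Q5), average over $L$, and note that $(W,P)$ is a function of $\mathbf L$ and the $W_i$. This gives
$$\mathrm H(U\mid W,P)\ge2t\log q-\frac{3t}k\Delta(\mathbf L).$$

Let $(X',P')$ be a conditionally independent copy of $(X,P)$ given $(U,W)$. Conditional independence gives $\mathrm I(U;P,P'\mid W)\le2\,\mathrm I(U;P\mid W)$. Since $\mathrm H(U\mid W)\le2t\log q$, we obtain
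$$\mathrm H(U\mid W,P,P')\ge2t\log q-\frac{6t}k\Delta(\mathbf L).\tag{7}$$

*Step 2: fixing the intersection outside $W$.* Put
$$Z=(X\cap X')\setminus U,\qquad g=\max(t-|Z|,0).$$
Given $(X,\mathbf L,U,W)$, the set $P\setminus X$ is independent of $P'$. It is a uniform subset, of a fixed size at most $qk$, of a set with at least $mk/2$ elements. As $|P'|\le qk$,
$$\mathbb E|(P\setminus X)\cap P'|\le2q^2k/m\le2t.$$
By symmetry, $\mathbb E|(P\cap P')\setminus Z|\le4t$.

Let $\Lambda$ be a dummy symbol if $g=0$, and otherwise let $\Lambda=(X\cap P\cap P',\,X'\cap P\cap P')$. Then $\Lambda$ determines $g$, and
$$\mathrm H(\Lambda\mid P,P')\le\log2+\log4\cdot\mathbb E\big[|P\cap P'|\,\mathbf 1_{g>0}\big]=O(t).\tag{8}$$

Fix a value of $\Gamma=(W,P,P',\Lambda)$ with $g>0$, and let $u,u'$ be possible values of $U$ given $\Gamma$. Take a value $x$ of $X$ that can accompany $u$, and a value $x'$ of $X'$ that can accompany $u'$. Their traces on $P\cap P'$ are prescribed by $\Lambda$, so
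$$|x\cap x'|=|u\cap u'|+t-g.$$
Since $x,x'\in A$, we have $|u\cap u'|\ne g-1$. Thus, given $\Gamma$, the support of $U$ is a $(g-1)$-avoiding code in $W_1\times\dots\times W_{2t}$. It follows that $\mathrm H(U\mid\Gamma)\le2t\log q-\mathbb E\phi(g)$. Together with (7) and (8), this proves (5).

*Step 3: the new kernel.* Let $Z_0$ consist of the first $t-g$ elements of $Z$, in a fixed order of $V$. Put $\mathbf L'=U\cup Z_0$, so that $|\mathbf L'|=3t-g$. Then
$$\mathrm H(X\mid\mathbf L')\ge\mathrm H(X\mid U,W,X')-\mathrm H(Z_0\mid X')\ge\mathrm H(X\mid U,W)-O(\tau).$$

Let $Q(N)$ be the number of sequences of $2t$ disjoint $(q-1)$-subsets of an $N$-set. The pair $(U,W)$ takes at most $|V|^{2t}Q(|V|)$ values. Given $(X,\mathbf L)$, it is uniform on at least $(k/2)^{2t}Q(|V|-k)$ values. Moreover $Q(|V|)/Q(|V|-k)\le(1+2/m)^{2tq}\le e^t$. Hence $\mathrm I(X;U,W)\le2t\log m+O(t)$, and so
$$\mathrm H(X\mid\mathbf L')\ge\mathrm H(X)-2t\log m-O(\tau).$$
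Since $b_\ell\le b_0-\ell\log m$, this proves (6). ∎

We apply Lemma 5 twice. The first application extends (Q1) to small agreements.

**Lemma 6.** *There is an absolute $c>0$ such that, for $m\ge2$ and $1\le a\le n/2$, every $(a-1)$-avoiding code in $[m]^n$ has density at most $m^{-ca}e^{O(n)}$.*

**Proof.** Restricting to the most popular symbol in a row and deleting that row lowers both the length and the forbidden agreement by one. It does not decrease the density.

If $a<20$, reduce in this way to a $0$-avoiding code. Such a code has density at most $1/m$, since it meets each coset of $\langle(1,\dots,1)\rangle$ modulo $m$ at most once.

Otherwise put $t=\lfloor a/10\rfloor\ge2$, and reduce to a $(t-1)$-avoiding code of length $k=n-a+t\ge10t$ and density $e^{-\psi}$. It suffices to prove $\psi\ge c't\log m-O(k)$ for an absolute $c'>0$. This is trivial if $m<(k/t)^2$, so assume (4).

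We have $\Delta(\varnothing)\le\psi+k$. Apply Lemma 5 with $\mathbf L=\varnothing$. For $t/2<g\le t$, the distance $2t-g+1$ lies in $[t,5t/3]$, so (Q1) gives $\phi(g)\ge c''t\log m$. If $\Pr(g>t/2)\ge\frac12$, then (5) gives the required bound. Otherwise $\mathbb Eg\le3t/4$, and (6) together with $\Delta(\mathbf L')\ge0$ gives $\psi\ge\frac t4\log m-O(k)$. ∎

**Proof of Proposition 4.** If $m<(k/t)^2$, take $L=\varnothing$ and use (1). Otherwise (4) holds. By compactness there is a kernel $\mathbf L$ of minimum defect.

Lemma 6 gives $\phi(g)\ge c'g\log m-O(t)$ for $0\le g\le t$. Combining this with (5) and (6),
$$\Delta(\mathbf L)\le\Delta(\mathbf L')\le\Delta(\varnothing)-t\log m+O(t/k)\Delta(\mathbf L)+O(\tau).$$

Put $\kappa=b_0-\log N_0$, so that $0\le\kappa\le2k$. By (1), we have $b_\ell=\log N_\ell+\kappa+O(t)$ for $\ell\le3t$, and
$$\Delta(\varnothing)-t\log m\le\kappa+\log(1/\delta)+O(t).$$
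Therefore
$$\Delta(\mathbf L)\le\kappa+(1+O(t/k))\log(1/\delta)+O(\tau).$$
On the other hand, $\mathrm H(X\mid\mathbf L)\le\mathbb E\log|A[\mathbf L]|$, so
$$\Delta(\mathbf L)\ge\kappa+\mathbb E\log\big(1/\mu_{\mathbf L}(A)\big)-O(t).$$
Some value of $\mathbf L$ is therefore the required face. ∎

**Proof of Theorem 2.** Apply Lemma 3 successively for $s=t-2,\dots,0$, each time deleting the family $D$. What remains is $t$-intersecting.

Each deleted $D$ is a subfamily of $A$, so it is $(t-1)$-avoiding. Let $c$ be the constant of Lemma 3. If $|D|\ge e^{-ck/2}N_t$, then Proposition 4 gives a face of size at most $3t$ with $\mu_L(D)>e^{-ck}$, a contradiction. So we delete at most $te^{-ck/2}N_t\le e^{-ck/3}N_t$ members in total. ∎

## 5. Balls are locally optimal

**Proposition 7.** *There is a constant $C_1$ with the following property. If $A\subseteq\Omega$ is $(t-1)$-avoiding and $\mathcal B$ is a ball with $|\mathcal B\setminus A|\le e^{-C_1\tau}N_t$, then $|A\setminus\mathcal B|\le\frac12|\mathcal B\setminus A|$.*

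**Proof.** Write $\mathcal B=\mathcal B(J)$ and $\delta=\min(1,|A\setminus\mathcal B|/N_t)$. We may assume $\delta>0$. Put $\theta=2/(2+\zeta)<1$. We show that
$$|\mathcal B\setminus A|\ge e^{-O(\tau)}\delta^{(1+\theta)/2}N_t.\tag{9}$$
For large $C_1$ this implies $\delta\le\frac12|\mathcal B\setminus A|/N_t<1$, which proves the proposition.

There is $T\subseteq J$ with $|T|<t+r$ such that $D=\{x\in A:x\cap J=T\}$ has size at least $2^{-|J|}\delta N_t$. Apply Proposition 4 to $D$ to get a face $L$. We enlarge $L$ to a face $F$ without decreasing the density of $D$.

* In (S), take $F=L\cup T$.
* In (C), partition $\Omega[L]$ according to the entries in the rows of $J$, and take the part $\Omega[F]$ in which $D$ is densest.
* In (P), do the same using the entries in the rows and columns of $J$.

In every case $|F|=O(t)$, $F\cap J=T$, and
$$\beta:=\mu_F(D)\ge\delta^{1+O(t/k)}e^{-O(\tau)}.\tag{10}$$

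Choose $T'\subseteq J$ with $|T'|=t+r$ and $|T\cap T'|\le t-1$. Put $j=t-1-|T\cap T'|$ and $h=k-|F|$. Consider the $j$-sets $G$ disjoint from $F$ for which $D[F\cup G]$ is nonempty, and write $\beta_G=\mu_{F\cup G}(D)$. By the choice of $F$, each $T'\cup G$ is a face. Let
$$Y_G=\{y\in\Omega[T'\cup G]:\ x\cap y=(T\cap T')\cup G\text{ for some }x\in D[F\cup G]\}.$$
These intersections have size $t-1$, so $Y_G\subseteq\mathcal B\setminus A$. We claim that
$$|Y_G|\ge\beta_G^{\theta}\,N_{t+r+j}\,e^{-O(t)}.\tag{11}$$

*Case (S).* Let $V'=V\setminus(F\cup J\cup G)$. The sets $V'\setminus x$ with $x\in D[F\cup G]$ have size $a=n-k-|J\setminus T|\ge k/\theta$. They form at least a fraction $\beta_G$ of the $a$-subsets of $V'$. By (Q4), at least a fraction $\beta_G^\theta$ of the $(k-t-r-j)$-subsets of $V'$ lie inside one of them. Adding $T'\cup G$ to such a subset gives a member of $Y_G$. Now use (2).

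*Case (C).* If a code has density $\alpha$, then the words that differ in every row from some codeword have density at least $\sqrt\alpha$. To see this, use induction on the length. Let the two largest densities of the sections in the last row be $\alpha_1$ and $u^2\alpha_1$, where $0\le u\le1$. The density in question is at least
$$\sqrt{\alpha_1}\,\frac{m-1+u}m\ge\sqrt{\alpha_1}\,\frac{2+u}3\ge\sqrt{\alpha_1\frac{1+2u^2}3}\ge\sqrt\alpha .$$
The middle inequality is equivalent to $(1-u)(1+5u)\ge0$.

Apply this in the $h-j$ rows outside $F\cup G$. In each row of $F$ not used by $T'$, choose any symbol other than that of $F$. This gives $|Y_G|\ge\sqrt{\beta_G}\,m^{h-j}(m-1)^{|F|-t-r}$, which implies (11).

*Case (P).* Fix $x\in D[F\cup G]$. By the usual derangement bound, at least a third of the permutations containing $T'\cup G$ have no further agreement with $x$. This proves (11).

Each $y$ lies in at most $\binom kj$ of the families $Y_G$. So (11) and (1) give
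$$|\mathcal B\setminus A|\ge e^{-O(\tau)}N_t\,m^{-j}\sum_G\beta_G^\theta.\tag{12}$$

Choose $x$ uniformly from $D[F]$, and let $\mathbf G$ be a uniform $j$-subset of $x\setminus F$. Write $p_G=\Pr(\mathbf G=G)$. Then
$$\beta_G=p_G\,\beta\binom hj\frac{N_{|F|}}{N_{|F|+j}}\ge p_G\,\beta\,(m/2)^j.$$
Apply (Q5) to a random ordering of $x\setminus F$, and use $\frac jh\log h!\ge\log j!$. This gives
$$\mathrm H(\mathbf G)\ge\frac jh\log|D[F]|\ge j\log(m/6)+\frac jh\log\beta.$$
By Jensen's inequality, $\sum_Gp_G^\theta\ge e^{(1-\theta)\mathrm H(\mathbf G)}$. Hence
$$\sum_G\beta_G^\theta\ge(m/6)^j\beta^{\theta+j/h}.$$
With (10) and (12), this proves (9). ∎

## 6. Stability for $t$-intersecting families

Let $M$ be the largest size of a $t$-intersecting subfamily of $\Omega$.

**Proposition 8.** *There is a constant $C_2$ with the following property. If $A\subseteq\Omega$ is $t$-intersecting and $|A|\ge M-\varepsilon N_t$, where $0\le\varepsilon\le e^{-C_2\tau}$, then $|\mathcal B\setminus A|\le2\varepsilon N_t$ for some ball $\mathcal B$.*

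Case (P) follows from (Q2). In the other cases, Proposition 7 shows that for every such $A$ and every ball $\mathcal B$,
$$|\mathcal B\setminus A|\le e^{-C_1\tau}N_t\quad\Longrightarrow\quad|\mathcal B\setminus A|\le2\varepsilon N_t,\tag{13}$$
since then $M-\varepsilon N_t\le|A|\le M-\frac12|\mathcal B\setminus A|$. As in [6, 13], we first treat compressed families and then undo the compressions. Implication (13) prevents errors from accumulating.

### 6.1 Shifted families

For $i<j$, the *shift* of a family $\mathcal G\subseteq2^{[n]}$ replaces $j$ by $i$ in each member containing $j$ but not $i$, unless the resulting set is already present. Shifts preserve the sizes of sets and the $t$-intersecting property. Repeated shifting ends in a *shifted* family, one fixed by all shifts.

The next lemma is a quantitative form of the generating-set argument of Ahlswede and Khachatrian [1]; see also [7]. We consider two weightings $\nu$ of $2^{[n]}$, each with a threshold $r^*$.

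1. $\nu$ counts the sets of size $k$, where $k\ge t$ and $n\ge2k-t+2$. Put $d=k-t+1$ and $r^*=(t-1)d/(n-2d)$.
2. $n=k$ and $\nu(u)=(m-1)^{k-|u|}$, for an integer $m\ge3$. Put $r^*=(t-1)/(m-2)$.

**Lemma 9.** *Let $\mathcal G\subseteq2^{[n]}$ be shifted and $t$-intersecting. There is a shifted, increasing, $t$-intersecting $\mathcal H\subseteq2^{[n]}$, membership in which depends only on the first $t+2\lfloor r^*\rfloor$ elements, such that*
$$\nu(\mathcal H)\ge\nu(\mathcal G)+k^{-2}\nu(\mathcal G\setminus\mathcal H).\tag{14}$$

**Proof.** Put $\gamma=k^{-2}$. Choose a $t$-intersecting $\mathcal H$ satisfying (14) and depending only on $[\ell]$, with $\ell$ minimal. Such families exist, since $\mathcal G$ is one. Upward closure and shifts inside $[\ell]$ preserve these properties, because $\mathcal G$ is shifted. So we may take $\mathcal H$ increasing and shifted. Suppose that $\ell>t+2\lfloor r^*\rfloor$.

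Let $w(a)$ be the total weight of the sets having a given trace of size $a$ on $[\ell]$. Let
$$\mathcal P=\{u\subseteq[\ell-1]:u\notin\mathcal H,\ u\cup\{\ell\}\in\mathcal H\},$$
and let $\mathcal P_a$ consist of its sets of size $a$, where $t-1\le a\le\ell-1$.

For $\mathcal Q\subseteq\mathcal P$, let $\mathcal H'$ consist of the sets whose trace on $[\ell-1]$ lies in $\mathcal H\cup\mathcal Q$. Compared with $\mathcal H$, it gains weight $w(|u|)$ for each $u\in\mathcal Q$ and loses weight $w(|u|+1)$ for each $u\in\mathcal P\setminus\mathcal Q$. It is $t$-intersecting provided $\mathcal Q$ is.

If $u,u'\in\mathcal P$ and $|u\cap u'|<t$, then $|u\cap u'|=t-1$ and $u\cup u'=[\ell-1]$. Indeed, if some $i<\ell$ lay in neither set, then $u\cup\{i\}$ and $u'\cup\{\ell\}$ would be members of $\mathcal H$ meeting in fewer than $t$ points. So conflicts occur only between $\mathcal P_a$ and $\mathcal P_b$ with $a+b=\ell+t-2$.

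For such $a,b$ we claim that
$$w(a)w(b)\ge(1+\gamma)^2w(a+1)w(b+1).\tag{15}$$
If $a=b$, then $\ell=t+2i$ and $a=t+i-1$ for an integer $i>r^*$, and we also claim that
$$i\,w(a)\ge(1+\gamma)\,a\,w(a+1).\tag{16}$$
We may assume that the right sides are positive.

For weighting 1, $w(a)=\binom{n-\ell}{k-a}$, so $w(a)/w(a+1)=(n-k+t-1-b)/(k-a)$. Thus
$$\frac{w(a)w(b)}{w(a+1)w(b+1)}=\Big(1+\frac{n-2k+t-1}{k-a}\Big)\Big(1+\frac{n-2k+t-1}{k-b}\Big),$$
which gives (15). When $a=b$ we have
$$\frac{i\,w(a)}{a\,w(a+1)}=1+\frac{i(n-2d)-(t-1)d}{a(k-a)}.$$
The last numerator is a positive integer, which gives (16).

For weighting 2, $w(a)/w(a+1)=m-1$, and $i(m-1)-a=i(m-2)-(t-1)$ is a positive integer. Both claims follow.

We now choose $\mathcal Q$. For each pair with $a\ne b$, (15) shows that after possibly exchanging $a$ and $b$,
$$|\mathcal P_a|\,w(a)\ge(1+\gamma)|\mathcal P_b|\,w(b+1).$$
Put $\mathcal P_a$ into $\mathcal Q$ and leave out $\mathcal P_b$. For $a=b$, some element of $[\ell-1]$ is missed by at least a fraction $i/(a+i)$ of $\mathcal P_a$. Put the members of $\mathcal P_a$ missing it into $\mathcal Q$.

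Then $\mathcal Q$ is $t$-intersecting. Using (16), the total gain is at least $1+\gamma$ times the total loss, so $\nu(\mathcal H')\ge\nu(\mathcal H)+\gamma\nu(\mathcal H\setminus\mathcal H')$. Hence $\mathcal H'$ satisfies (14), contradicting the minimality of $\ell$. ∎

We can now prove Proposition 8 in two special situations:

* in (S), when $A=\mathcal G$ is shifted;
* in (C), when $A=\{x:\{i:x_i=1\}\in\mathcal G\}$ for a shifted $t$-intersecting $\mathcal G$.

Apply Lemma 9 with weighting 1 or 2 respectively. Put $r=\lfloor r^*\rfloor\le(t-1)/(m-2)$ and $\ell=t+2r$. Let $A_1\subseteq\Omega$ be the family corresponding to $\mathcal H$. Since $|A_1|\le M$, (14) gives
$$|A_1|\ge|A|,\qquad|A\setminus A_1|\le k^2\varepsilon N_t,\qquad |A\triangle A_1|\le3k^2\varepsilon N_t.$$
It suffices to show that $A_1$ lies in a ball $\mathcal B$. Then $|\mathcal B\setminus A|\le(k^2+1)\varepsilon N_t$, and (13) applies. The containment is immediate if $r=0$, so assume $r\ge1$, and hence $t\ge2$.

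*Case (C).* Both $\nu(\mathcal H)$ and the maximum weight in (Q3) are multiples of $m^{k-\ell}=m^{-2r}N_t>\varepsilon N_t$. Both lie in $[M-\varepsilon N_t,M]$, so they are equal. By (Q3), $A_1$ is a ball $\mathcal B(J)$ with $J\subseteq[k]\times\{1\}$.

*Case (S).* Here $n\le(t+1)k\le k^2$. Following [1], pass to complements. The complements of the members of $A$ form an $(n-k)$-uniform, $(n-2k+t)$-intersecting family, which is shifted for the reversed order. Lemma 9 applies to it because $t\ge2$. Its parameter $d$ is unchanged and its threshold is $d-r^*$. Note that
$$(n-2k+t)+2\lfloor d-r^*\rfloor\le n-(\ell-2).$$
Taking complements again, we get a $t$-intersecting $A_2\subseteq\Omega$ that is invariant under permutations of $[\ell-2]$ and satisfies $|A\triangle A_2|\le3n^2\varepsilon N_t$.

Thus $|A_1\triangle\pi A_1|\le12k^4\varepsilon N_t$ for every such permutation $\pi$. But $A_1$ depends only on $[\ell]$, and by (1) and (2) each trace on $[\ell]$ is shared by at least $e^{-O(t)}N_t$ members of $\Omega$. For large $C_2$, it follows that $\mathcal H$ is invariant under permutations of $[\ell-2]$.

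Suppose $A_1\not\subseteq\mathcal B([\ell])$. Since $\mathcal H$ is increasing and shifted, it contains $[t+r-1]$. Every $u\in\mathcal H$ then has $|u\cap[\ell-2]|\ge t+r-1$, since otherwise some $\pi u$ would meet $[t+r-1]$ in at most $t-1$ points. Hence $A_1\subseteq\mathcal B([\ell-2])$, as required.

### 6.2 Undoing the compressions

Let $A$ be any family as in Proposition 8. In (S), shift it until it is shifted.

In (C), first apply the compressions that change a given symbol in a given row to $1$, unless the resulting word is already present. These preserve size and $t$-intersection [13, §4.1]. When none changes the code, any two codewords share $t$ ones, because their other agreements can be changed to $1$ in one of the words. So the sets $\{i:x_i=1\}$ form a $t$-intersecting family $\mathcal G$. Enlarge the code to $\{x:\{i:x_i=1\}\in\mathcal G\}$, which adds at most $\varepsilon N_t$ words. Then shift $\mathcal G$ until it is shifted.

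Every family in this sequence is $t$-intersecting and has size at least $M-\varepsilon N_t$. By §6.1, the last one misses at most $2\varepsilon N_t$ members of some ball. We carry this property backwards. By (13), at each step it suffices to find a ball with $O(\varepsilon)N_t$ missing members. This is trivial for the enlargement.

Any other step $A\to A^*$ is associated with an involution $\sigma$ of $V$ that preserves $\Omega$. It swaps two elements, two symbols in one row, or two rows. For all $x\in\Omega$,
$$|A\cap\{x,\sigma x\}|=|A^*\cap\{x,\sigma x\}|.$$
Suppose $|\mathcal B\setminus A^*|\le2\varepsilon N_t$, where $\mathcal B=\mathcal B(J)$. We show that either $\mathcal B$ or $\sigma\mathcal B$ works for $A$. In particular, $J\subseteq[k]\times\{1\}$ remains true while the row swaps are being undone.

The family $A$ misses at most $2\varepsilon N_t$ members of the $\sigma$-invariant family $\mathcal B\cap\sigma\mathcal B$. So we may assume $\sigma J\ne J$. Then $\sigma$ moves exactly one element $v$ of $J$, and
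$$\mathcal X:=\mathcal B\setminus\sigma\mathcal B=\{x:v\in x,\ \sigma v\notin x,\ |J\setminus x|=r\}.$$

Join $x,x'\in\mathcal X$ if $|x\cap\sigma x'|=t-1$. This holds exactly when the $r$-subsets $J\setminus x$ and $J\setminus x'$ of $J\setminus\{v\}$ are disjoint and, in addition:

* in (S), $x\setminus J$ and $x'\setminus J$ are disjoint;
* in (C), $x$ and $x'$ differ in all rows not used by $J\cup\sigma J$.

The graph is therefore a balanced blow-up of a tensor product. One factor is the Kneser graph $K(t+2r-1,r)$, omitted if $r=0$. The other is $K(n-t-2r-1,k-t-r)$ in (S), and a tensor power of $K(m,1)$ in (C).

For $a>2b$, the nontrivial normalised eigenvalues of $K(a,b)$ have absolute value at most $b/(a-b)$. For each of our factors this is at most $\lambda:=1/(m-1)\le1/(1+\zeta)$. So the same bound holds for the whole graph.

Let $\alpha_1,\alpha_2$ be the densities in $\mathcal X$ of $\mathcal X\cap A$ and $\mathcal X\cap\sigma A$. These two sets cover $\mathcal X\cap A^*$, so $\alpha_1+\alpha_2\ge1-\xi$, where $\xi=2\varepsilon N_t/|\mathcal X|$. There are no edges between them, since $A$ is $t$-intersecting. The expander mixing lemma gives
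$$\alpha_1\alpha_2\le\lambda^2(1-\alpha_1)(1-\alpha_2)\le\lambda^2(\xi+\alpha_1\alpha_2).$$
Hence $\alpha_1\alpha_2=O(\xi)$, and so $\max(\alpha_1,\alpha_2)\ge1-O(\xi)$. Thus $A$ misses $O(\varepsilon)N_t$ members of $\mathcal B$ or of $\sigma\mathcal B$. This proves Proposition 8. ∎

## 7. Proof of Theorem 1

Let $A$ be a largest $(t-1)$-avoiding family, so that $|A|\ge M$. By Theorem 2, it contains a $t$-intersecting family of size at least $M-e^{-ck}N_t$.

When $k/t$ is large enough, $2e^{-ck}\le e^{-\max(C_1,C_2)\tau}$. Proposition 8 then gives a ball $\mathcal B$ with $|\mathcal B\setminus A|\le2e^{-ck}N_t$. By Proposition 7, $|A\setminus\mathcal B|\le\frac12|\mathcal B\setminus A|$. Therefore
$$M\le|A|\le|\mathcal B|-\tfrac12|\mathcal B\setminus A|\le M-\tfrac12|\mathcal B\setminus A|.$$
So $\mathcal B\setminus A$ is empty, and hence so is $A\setminus\mathcal B$. Thus $A=\mathcal B$. ∎
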